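\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amssymb,amsmath,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\ep{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof#1.}\ }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\title{\large\textbf{THE ENDPOINT MULTILINEAR RESTRICTION ESTIMATE WITH SHARP DEPENDENCE ON THE TRANSVERSALITY}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the endpoint $d$-linear restriction estimate for subsets of any compact $C^2$ hypersurface of $\R^d$ with definite second fundamental form. The dependence on the transversality is sharp, and there is no loss in the radius.
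\end{abstract}

\section{Introduction}

Let $d\ge2$, and let $S$ be a compact subset of a $C^2$ hypersurface of $\R^d$ with definite second fundamental form. Denote by $d\sigma$ the surface measure, by $n$ the unit normal, and by
\[
\mathfrak R^*f(x)=\int_S e^{ix\cdot\zeta}f(\zeta)\,d\sigma(\zeta)
\]
the extension operator. Bennett--Carbery--Tao \cite{BCT} bounded a product of $d$ extensions from transversal hypersurfaces in $L^{2/(d-1)}(B_R)$, with a constant that grows slowly with $R$, and conjectured that the growth can be removed. See \cite{Be} for another proof, \cite{T} for global estimates away from the endpoint, and \cite{BG} for the application to the linear problem. The dependence on the transversality was determined by Ramos \cite{R} in the following case.

\begin{theorem}[Ramos]\label{ramos}
Let $S=\{(\xi,\frac12|\xi|^2):\xi\in[0,2]^2\}$, and suppose that $S_1,S_2,S_3\subset S$ satisfy $|n(\zeta_1)\wedge n(\zeta_2)\wedge n(\zeta_3)|\sim\theta$ whenever $\zeta_j\in S_j$. There are constants $C,\kappa$ such that, for $f_j\in L^2(S_j)$ and $R\ge2$,
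\[
\Big\|\prod_{j=1}^3\mathfrak R^*f_j\Big\|_{L^1(B_R)}\le C\theta^{-\frac12}(\log_2R)^\kappa\prod_{j=1}^3\|f_j\|_{L^2}.
\]
\end{theorem}

The Kakeya counterpart holds without a logarithm, by Guth's polynomial method \cite{G}. Recently He--Jian \cite{HJ} and Brazitikos--Carbery \cite{BC} obtained endpoint Kakeya inequalities by optimal transport, in the former case starting from Serre's inequality for divergence-free tensors \cite{S}. Lewko \cite{L} proved the global endpoint restriction estimate for the paraboloid, by solving a Monge--Amp\`ere equation on each time slice (we follow the account in \cite{HJ}). Thus for the paraboloid the removal of the logarithm is due to him.

Our main result has both the endpoint and the sharp factor, in every dimension and for every surface $S$ as above.

\begin{theorem}\label{MT}
Let $\Lambda\ge1$, $\theta>0$, and let $S_1,\dots,S_d\subset S$ be measurable sets such that
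\begin{equation}\label{H}
\theta\le|n(\zeta_1)\wedge\dots\wedge n(\zeta_d)|\le\Lambda\theta
\end{equation}
whenever $\zeta_j\in S_j$. There is a constant $C$, depending only on $S$ and $\Lambda$, such that for all $f_j\in L^2(S_j)$
\begin{equation}\label{main}
\Big\|\prod_{j=1}^d\mathfrak R^*f_j\Big\|_{L^{\frac2{d-1}}(\R^d)}\le C\theta^{-\frac12}\prod_{j=1}^d\|f_j\|_{L^2}.
\end{equation}
\end{theorem}

The power of $\theta$ cannot be improved, see Remark \ref{sharp}. We can also dispense with the upper bound in \eqref{H} in two situations. The sign condition below is automatic, after reordering, if the $S_j$ are connected and transversal.

\begin{theorem}\label{OS}
Let $0<\theta\le1$, and let $S_1,\dots,S_d\subset S$ be measurable sets such that $\det(n(\zeta_1),\dots,n(\zeta_d))\ge\theta$ whenever $\zeta_j\in S_j$.

i) If any $d-1$ of these $d$ normals have a wedge product of norm at least $c>0$, then \eqref{main} holds with $C$ depending only on $S$ and $c$.

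ii) If $d=3$, then with no further assumption \eqref{main} holds with $C=C_S(\log\frac2\theta)^{3/2}$.
\end{theorem}

One would like \eqref{main} for arbitrary sets under the lower bound in \eqref{H} alone. We have not proved this. The transport method loses the square of the transversality factor, as in \cite[Theorem 1.2]{HJ}, unless the determinant is essentially constant.

The proof of Theorem \ref{MT} goes as follows. A linear change of variables reduces us to $\theta\sim1$, but destroys all control of the size and curvature of the pieces. We show that this affects only boundedly many scales. Between two of them, each piece looks like a convex hypersurface of bounded, possibly vanishing, curvature. So it is enough to have a lossless estimate for such hypersurfaces, which is Theorem \ref{convex}.

To prove that estimate we attach to the functions a positive tensor which is almost divergence-free at large scales, and test it against transport potentials. The errors are proportional to the largest of the $d$ local densities, while the term available to absorb them is proportional to the smallest. We therefore stop at the first scale where the densities become very different. There, either the determinant of the tensor is so large that a logarithmic loss is harmless, or some of the normals lie close to a common subspace. In the second case convexity splits the problem into two problems of lower dimension. This last step imitates the factorisation of Brascamp--Lieb inequalities along critical subspaces \cite{BCCT}.

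\section{Notation}

We write $p=\frac1{d-1}$, so that $1+p=dp$.

Implicit constants may depend on $d$ and on the fixed parameters $S,\Lambda,L,M,c,\kappa$, but never on $\theta$, $\delta$ or the scales. Constants in $O(\ep)$ depend only on $d$.

$B(x,r)$ is a ball, $\pi_W$ is the orthogonal projection onto a subspace $W$, and for $I\subset\{1,\dots,d\}$ we write $\pi_I$ for the projection onto the span of $\{e_j\}_{j\in I}$. For symmetric matrices, $G:H=\tr(GH)$, and inequalities are in the sense of quadratic forms. The Fourier multiplier with symbol $\mu$ is $\mu(D)$.

A \emph{potential} is a smooth convex function $\phi$ on $\R^d$ with $|\nabla\phi|\le1$ and bounded Hessian.

Fix an even Schwartz function $\eta\ge0$ with $\int\eta=1$ and $\widehat\eta$ supported in $B(0,1)$. Let $k=c_d\,\eta*(1+|\cdot|)^{-d-2}$, with $\int k=1$, and write $k_r=r^{-d}k(\cdot/r)$, $\eta_r=r^{-d}\eta(\cdot/r)$. Then $k_r*k_R\sim k_R$ for $r\le R$, and $k_r(x)\sim k_{r'}(x')$ if $r\sim r'$ and $|x-x'|\lesssim r$.

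If $q$ is convex with $D^2q\le L$, then $q_r$ is its mollification at scale $1/r$ by a fixed even mollifier. Thus
\begin{equation}\label{moll}
|q-q_r|\lesssim r^{-2},\qquad|\nabla q-\nabla q_r|\lesssim r^{-1},\qquad|\partial^\alpha D^2q_r|\lesssim_\alpha r^{|\alpha|}.
\end{equation}

\section{Local orthogonality and conservation}

We begin with three lemmas. Functions may take values in a Hilbert space. Fix $\psi\in C_c^\infty$ with $\sum_{\tau\in\Z^d}\psi(\cdot-\tau)=1$.

\begin{lemma}\label{orth}
Let $r>0$ and $F_\tau=\psi(rD-\tau)F$.

a) $\sum_\tau|F_\tau|^2\lesssim|F|^2*k_r\lesssim\sum_\tau|F_\tau|^2*k_r$. In particular $|F|^2\lesssim|F|^2*k_r$ if the Fourier support of $F$ has diameter $\lesssim1/r$.

b) If $|\partial^\alpha\mu|\lesssim_\alpha r^{|\alpha|}$ for all $\alpha$, then $|\mu(D)F|^2*k_r\lesssim|F|^2*k_r$.

c) If $b(\zeta,\zeta')$ satisfies the same bounds and vanishes for $|\zeta-\zeta'|\ge1/r$, then
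\[
\Big|\iint b(\zeta,\zeta')e^{ix\cdot(\zeta-\zeta')}\langle\widehat F(\zeta),\widehat{F'}(\zeta')\rangle\,d\zeta d\zeta'\Big|\lesssim(|F|^2+|F'|^2)*k_r(x).
\]
\end{lemma}

\pf{} The first inequality in a) is Bessel's inequality on cubes of side $2\pi r$, summed using the decay of $\check\psi$. For the second, multiply $F$ by a band-limited bump adapted to $B(x,r)$, use Plancherel, and average in $x$ against $k_r$. For b) and c), expand the symbol in a Fourier series on each cube of side $\sim1/r$. The coefficients decay rapidly and uniformly, so both claims follow from a) and Cauchy--Schwarz. \qed

The next lemma is the argument of Serre \cite{S}, see also \cite{HJ}.

\begin{lemma}\label{serre}
Let $G\ge0$ be a continuous matrix function with $\int G:D^2\phi\le B$ for every potential $\phi$. Then $\int(\det G)^p\lesssim B^{dp}$.
\end{lemma}

\pf{} Let $w$ be a bounded, compactly supported probability density. By the theorems of Brenier \cite{Br} and McCann \cite{Mc}, there is a convex $1$-Lipschitz function on $\R^d$ whose almost everywhere defined Hessian $H$ satisfies $\det H=|B(0,1)|\,w$. Its mollifications are potentials, so Fatou's lemma gives $\int G:H\le B$. Since $G:H\ge d(\det G\det H)^{1/d}$, we get $\int(w\det G)^{1/d}\lesssim B$. Now take $w$ proportional to a truncation of $(\det G)^p$. \qed

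\begin{lemma}\label{alg}
Let $\ep$ be small depending on $d$. Let $G_j=a_j(e_j\otimes e_j+O(\ep))\ge0$ with $a_j>0$, and $G=\sum_{j=1}^dG_j$.

a) $G\ge\frac12\min_ja_j$ and $\det G\gtrsim\prod_ja_j$.

b) If $\max_j a_j\ge K^d\min_j a_j$ with $K>1$, there are a nonempty proper subset $I$ of $\{1,\dots,d\}$, a subspace $W$ with $\pi_W=\pi_I+O(\ep)$, and $\varsigma\ge0$ such that
\[
\tr(\pi_{W^\perp}G_i)\le d\varsigma a_i\quad(i\in I),\qquad\det G\gtrsim K\varsigma\prod_ja_j.
\]
\end{lemma}

\pf{} Suppose $a_1\ge\dots\ge a_d$, and order eigenvalues decreasingly. We have $G\ge a_iP_i$, where $P_i=\sum_{j\le i}G_j/a_j=\pi_{\{1,\dots,i\}}+O(\ep)$. Hence the $i$-th eigenvalue of $G$ is at least $a_i/2$, which gives a). For b), choose $m$ with $a_m\ge Ka_{m+1}$ and let $I=\{1,\dots,m\}$. Let $W$ be spanned by the first $m$ eigenvectors of $P_m$, and let $\varsigma$ be its next eigenvalue. The bound for the traces is clear, and the $(m+1)$-th eigenvalue of $G$ is at least $a_m\varsigma\ge K\varsigma a_{m+1}$. \qed

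From now on $\ep=\ep_d$ is a small constant depending only on $d$. We fix $L\ge1$ and $0<\delta\le1$.

\begin{definition}\label{type}
Let $F=(F_\iota)$ be a countable family of Hilbert space valued functions, with $|F|=(\sum_\iota|F_\iota|^2)^{1/2}\in L^2(\R^d)$. We say that $F$ is of type $(j,\delta)$ if for each $\iota$ there is a convex function $q_\iota\in C^{1,1}(\R^d)$ with
\[
D^2q_\iota\le L,\qquad|\nabla q_\iota-e_j|\le\ep\qquad\text{on }\R^d,
\]
such that $\widehat{F_\iota}$ is supported in a set of diameter at most $L$ on which $|q_\iota|\le L\delta$.
\end{definition}

We omit $\iota$ from the notation: a multiplier built from $q$ acts on $F_\iota$ through $q_\iota$. Put $V=\nabla q(D)$. We define the density and the tensor of $F$ by
\[
\rho=|F|^2,\qquad G=\big(\mathrm{Re}\langle V_aF,V_bF\rangle\big)_{a,b=1}^d\ge0.
\]

The symbol $\nabla q$ is only Lipschitz, so $V$ is not local enough for our purposes. We get round this by enlarging $F$. Consider the following symbols $g$, with weights $a_g$: the coordinates of $(\nabla q-e_j)/\ep$, with weight $\frac14$; and, for each dyadic $r\ge1$, the symbol $q_r/(r^{-2}+\delta)$ and the coordinates of $r(\nabla q-\nabla q_r)$, with weight $c_0r^{-1/4}$. By \eqref{moll} they are uniformly bounded on the Fourier support of $F$. We choose $c_0=c_0(d,L)$ so that $\sum_ga_g|g|^2\le\frac12$ there.

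\begin{definition}
We denote by $\mathcal SF$ the family of all functions $(a_{g_1}\cdots a_{g_m})^{1/2}g_1(D)\cdots g_m(D)F$, where $(g_1,\dots,g_m)$ runs over all finite words, including the empty one. Families of the form $\mathcal SF$ are called saturated.
\end{definition}

Clearly $\mathcal SF$ has the same type as $F$, $|F|\le|\mathcal SF|$ and $\|\mathcal SF\|_2^2\le2\|F\|_2^2$. Since multipliers commute, a bounded multiplier sends saturated families to saturated families. If $F$ is saturated, then $a_g|g(D)F|^2\le|F|^2$ at every point. In particular
\begin{equation}\label{sat}
G=\rho\,(e_j\otimes e_j+O(\ep)),\qquad|(\nabla q-\nabla q_r)(D)F|^2\lesssim r^{-7/4}\rho.
\end{equation}

In the next three propositions $F_j$ is saturated of type $(j,\delta)$, with density $\rho_j$ and tensor $G_j$, for $j=1,\dots,d$. We write $\rho=\sum_j\rho_j$ and $G=\sum_jG_j$.

\begin{proposition}\label{cons}
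For $r\ge1$ we have $\|\dv(G*k_r)\|_1\lesssim(r^{-2}+\delta)\|\rho\|_1$. If $1\le r\lesssim\delta^{-2/3}$, then also
\[
|\dv(G*k_r)|\lesssim r^{-5/4}\rho*k_r.
\]
\end{proposition}

\begin{proposition}\label{refine}
Let $s\ge1$ and $1\le r\sim r'\sim s^{9/10}\lesssim\delta^{-2/3}$. Let $\chi$ be supported in $B=B(x_0,s)$, with $|\nabla^m\chi|\lesssim s^{-m}$ for $m\le3$. Then for every potential $\phi$
\[
\Big|\int\chi\,(G*k_r-G*k_{r'}):D^2\phi\Big|\lesssim s^{-1/10}\,\rho*k_s(x_0)\int_{2B}\Delta\phi.
\]
\end{proposition}

\begin{proposition}\label{log}
There is $C=C(d,L)$ such that for $1\le r\le R\lesssim\delta^{-2/3}$
\[
\fint_{B(x,R)}\prod_j(\rho_j*k_r)^p\lesssim\Big(\frac{\log2R}{\log2r}\Big)^C\prod_j(\rho_j*k_R(x))^p.
\]
\end{proposition}

\pf{ of Proposition \ref{cons}} We treat one family $F$. Fix $b$ and put $F'=V_bF$, which is saturated and satisfies $|F'|\lesssim|F|$. Up to a constant, the $b$-th coordinate of $\dv(G*\eta_r)$ is the imaginary part of the expression in Lemma \ref{orth} c) with symbol $\widehat\eta(r(\zeta-\zeta'))\,(\zeta-\zeta')\cdot\nabla q(\zeta)$. Replace $r$ by a comparable dyadic number in $q_r$, and write
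\begin{align*}
(\zeta-\zeta')\cdot\nabla q(\zeta)={}&(\zeta-\zeta')\cdot(\nabla q-\nabla q_r)(\zeta)+q_r(\zeta)-q_r(\zeta')\\
&+\big[q_r(\zeta')-q_r(\zeta)-\nabla q_r(\zeta)\cdot(\zeta'-\zeta)\big].
\end{align*}
By Taylor's formula and \eqref{moll}, the bracket times $r^2\widehat\eta(r(\zeta-\zeta'))$ satisfies the hypotheses of Lemma \ref{orth} c). So do $\widehat\eta(r(\zeta-\zeta'))$ and its product with $r(\zeta-\zeta')$. Convolving with the other factor of $k_r$, we obtain
\[
|\dv(G*k_r)|\lesssim(r^{-2}+\delta)\Big(|F|^2+\sum_g|g(D)F|^2+\sum_{g,b}|g(D)V_bF|^2\Big)*k_r,
\]
where $g$ runs over the $d+1$ symbols attached to the scale $r$. The first claim follows from Plancherel. By saturation the sum in parentheses is $\lesssim r^{1/4}|F|^2$, and $\delta\lesssim r^{-3/2}$ gives the second claim. \qed

\pf{ of Proposition \ref{refine}} Subtract from $\phi$ its tangent plane at $x_0$, and put $N=s^{1-d}\int_{2B}\Delta\phi$. On $\partial(2B)$ convexity gives $0\le\phi\le2s\,\partial_\nu\phi$, and the mean of $\partial_\nu\phi$ there is $\sim N$. Since $\phi$ is subharmonic, $\phi\lesssim sN$ on $\frac32B$. By convexity again, $|\nabla\phi|\lesssim N$ on $B$.

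Let $\Gamma=G*k_r-G*k_{r'}$ and $H=\phi D^2\chi$. Two integrations by parts give
\[
\int\chi\,\Gamma:D^2\phi=\int\Gamma:H+\int(\phi\nabla\chi-\chi\nabla\phi)\cdot\dv\Gamma.
\]
By Proposition \ref{cons}, the last term is $\lesssim Nr^{-5/4}s^d\rho*k_s(x_0)$, and $r^{-5/4}\lesssim s^{-11/10}$. The function $H$ is supported in $B$ and has Lipschitz constant $\lesssim Ns^{-2}$. Hence
\[
|H*k_r-H*k_{r'}|\lesssim Ns^{-2}r\,s^dk_s(\cdot-x_0),
\]
as one sees by using the first moment of $k$ inside $2B$ and its decay outside. Since $|G|\lesssim\rho$, it follows that $|\int\Gamma:H|\lesssim Ns^{d-11/10}\rho*k_s(x_0)$. \qed

\pf{ of Proposition \ref{log}} Suppose first that $R\le(2r)^{10/9}$, and normalise $\rho_j*k_R(x)=1$ for each $j$. Let $\chi\ge0$ be a bump adapted to $B(x,2R)$ and equal to $1$ on $B(x,R)$. For any potential, integration by parts and Proposition \ref{cons} give
\[
\int\chi\,(G*k_r):D^2\phi\lesssim(R^{-1}+r^{-5/4})\int_{B(x,2R)}\rho*k_r\lesssim R^{d-1}.
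\]
By Lemma \ref{serre}, $\int_{B(x,R)}\det(G*k_r)^p\lesssim R^d$. By \eqref{sat} and Lemma \ref{alg} a), $\det(G*k_r)\gtrsim\prod_j\rho_j*k_r$, which proves this case. Estimates for two consecutive ranges of scales can be composed, by averaging over balls of the intermediate radius. In general $1+O(\log(\log2R/\log2r))$ such steps suffice. \qed

\section{Multilinear estimate}

We will deduce Theorem \ref{MT} from the following result, in which no lower bound on the curvature is assumed. For $d=1$ the norm on the left is that of $L^\infty$.

\begin{theorem}\label{convex}
For each $d\ge1$ there is $\ep_d>0$ with the following property. If $F_j$ is of type $(j,\delta)$ for $j=1,\dots,d$, then
\[
\Big\|\prod_{j=1}^d|F_j|\Big\|_{L^{\frac2{d-1}}(\R^d)}\le C_{d,L}\,\delta^{\frac d2}\prod_{j=1}^d\|F_j\|_2.
\]
\end{theorem}

We also need to normalise the directions.

\begin{lemma}\label{norm}
Let $U_1,\dots,U_d\subset\R^d$ be bounded sets with $\theta\le|\det(v_1,\dots,v_d)|\le\Lambda\theta$ for all $v_j\in U_j$. There are an invertible linear map $T$ and numbers $\lambda_j>0$ such that the sets $\lambda_jTU_j$ lie in the closed unit ball and $|\det|\ge c_d/\Lambda$ on their product.
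\end{lemma}

\pf{} Put $\Pi(T)=\prod_j\sup_{v\in U_j}|Tv|$. If $|\det T|=1$, then $\Pi(T)\ge\theta$. Apply a map that minimises $\Pi$ among these to within a factor $2$, and rescale each set so that $\sup_{U_j}|v|=1$. The new sets satisfy $\Pi(T)\ge\frac12$ whenever $|\det T|=1$, and it is enough to show that $\sup|\det|\ge c_d$ for them.

If not, a Hausdorff limit gives compact sets with the same two properties on whose product the determinant vanishes. Rado's theorem \cite{Ra} says that sets admit linearly independent representatives if any $m$ of them span at least $m$ dimensions. So there is $I$ such that the $U_j$, $j\in I$, lie in a subspace $W$ of dimension $l<|I|$. For $s<1$, let $T$ be multiplication by $s^{d-l}$ on $W$ and by $s^{-l}$ on $W^\perp$. Then $\Pi(T)\le s^{d(|I|-l)}$, a contradiction for small $s$. \qed

\pf{ of Theorem \ref{MT}} \emph{Invariant form.} By cutting off Taylor remainders, we cover $S$ by finitely many patches, each contained after a rotation in the graph of a function on $\R^{d-1}$ whose Hessian is everywhere comparable to the identity. So we may suppose that $S_j\subset\{q_j=0\}$, where
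\begin{equation}\label{ell}
A_j\le D^2q_j\le MA_j\quad\text{on }\R^d
\end{equation}
for a constant matrix $A_j\ge0$, and $|\nabla q_j|\sim1$ on $S_j$. Put $d\sigma_j=d\sigma/|\nabla q_j|$ and $u_j(x)=\int e^{ix\cdot\zeta}f_j\,d\sigma_j$. We prove that, if $\theta\le|\det(\nabla q_1,\dots,\nabla q_d)|\le\Lambda\theta$ on the product of bounded sets $S_j\subset\{q_j=0\}$, then
\begin{equation}\label{inv}
\Big\|\prod_ju_j\Big\|_{\frac2{d-1}}\le C_{d,M,\Lambda}\,\theta^{-\frac12}\prod_j\|f_j\|_{L^2(d\sigma_j)}.
\end{equation}
Both \eqref{ell} and \eqref{inv} are invariant under linear changes of variables and under $q_j\mapsto\lambda_jq_j$, $\lambda_j>0$. Apply Lemma \ref{norm} to the sets $\nabla q_j(S_j)$, cut them into $O(1)$ small pieces, and make one more linear change of variables for each choice of pieces. We may then assume that $|\nabla q_j-e_j|\le\ep$ on $S_j$, and $\theta\sim1$. We have no control of the matrices $A_j$.

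\emph{Scales between eigenvalues.} Let $\rho_j=|u_j|^2$. Suppose that $0<r\le R$ and that no $A_j$ has an eigenvalue in $(r,R)$. We claim that
\begin{equation}\label{range}
\fint_{B(x_0,R)}\prod_j(\rho_j*k_r)^p\lesssim\prod_j(\rho_j*k_R(x_0))^p.
\end{equation}
Let $Z$ be spanned by the eigenvectors of $A_j$ with eigenvalue at least $R$, and define
\[
Q_j(\zeta)=\inf_{w\in\R^d}\big[q_j(\zeta-w)+e_j\cdot w+\ep|\pi_{Z^\perp}w|\big].
\]
For $\zeta\in S_j$, the bracket is at least $q_j(\zeta)-\ep|\pi_Zw|+\frac R2|\pi_Zw|^2$ by \eqref{ell}. Hence $-R^{-1}\le Q_j\le0$ on $S_j$. The function $Q_j$ is convex, and $Q_j(\zeta)-e_j\cdot\zeta$ is $\ep$-Lipschitz and invariant under translations along $Z$. Its second differences with step $y\in Z^\perp$ are at most $M A_jy\cdot y\le Mr|y|^2$. Therefore
\[
0\le D^2Q_j\le Mr,\qquad|\nabla Q_j-e_j|\le\ep\qquad\text{on }\R^d.
\]

Let $\Psi$ be a Schwartz function with $|\Psi|\ge1$ on $B(0,1)$ and Fourier support in $B(0,1)$. Let $u_{j,\tau}=\psi(rD-\tau)u_j$, and consider the functions
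\[
F_{j,\tau}(x)=\Psi\Big(\frac{x-x_0}R\Big)\big(u_{j,\tau}(x-y)\big)_{y\in\R^d},
\]
with values in $L^2(k_r(y)dy)$. By Lemma \ref{orth} a), the family $F_j=(F_{j,\tau})_\tau$ satisfies $|F_j|^2\gtrsim\rho_j*k_r$ on $B(x_0,R)$ and $\|F_j\|_2^2\lesssim R^d\rho_j*k_R(x_0)$. Each $\widehat{F_{j,\tau}}$ is supported in a set of diameter $\lesssim1/r$ on which $|Q_j|\lesssim1/R$. So $F_j(r\,\cdot)$ is of type $(j,r/R)$, with symbol $rQ_j(\cdot/r)$ and $L\lesssim M$. Theorem \ref{convex} gives $\int\prod_j|F_j|^{2p}\lesssim R^{-dp}\prod_j\|F_j\|_2^{2p}$, and \eqref{range} follows.

\emph{Conclusion.} For $r$ small enough, $\rho_j\lesssim\rho_j*k_r$ by Lemma \ref{orth} a). For any $R>r$, the eigenvalues of the $A_j$ cut $[r,R]$ into at most $d^2+1$ intervals. Composing the estimates \eqref{range}, we get
\[
\int_{B(0,R)}\prod_j\rho_j^p\lesssim R^d\prod_j(\rho_j*k_R(0))^p.
\]
By convexity, a line parallel to $e_j$ meets $S_j$ at most once, and $\partial_jq_j\sim1$ on $S_j$. Plancherel's theorem on the hyperplanes $x_j=\text{const}$ thus gives $\rho_j*k_R\lesssim R^{1-d}\|f_j\|_2^2$. Letting $R\to\infty$ we obtain \eqref{inv}. \qed

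\begin{remark}\label{sharp}
Take interior points $\zeta_j\in S$ whose normals $n_j$ have determinant of modulus $\theta$, and let $\omega_1,\dots,\omega_d$ be the dual basis. For very small $s$, let $f_j$ be the characteristic function of $S_j=S\cap\{\zeta_j+\sum_it_i\omega_i:|t_i|\le s\}$. Then $\sigma(S_j)\sim s^{d-1}\theta^{-1}$, and $|\mathfrak R^*f_j|\gtrsim\sigma(S_j)$ on the set $\{\sum_ix_in_i:|x_i|\le(2ds)^{-1}\}$, which has measure $\sim\theta s^{-d}$. So the two sides of \eqref{main} are comparable.
\end{remark}

We prove Theorem \ref{convex} by induction on $d$. If $d=1$, the Fourier support of each component lies in an interval of length $\lesssim\delta$, and the result is Bernstein's inequality. Now let $d\ge2$, assume the theorem in all lower dimensions, and take $\ep_d$ much smaller than $\ep_1,\dots,\ep_{d-1}$. The induction hypothesis enters only through the next proposition.

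\begin{proposition}\label{flag}
Let $F_j$ be saturated of type $(j,\delta)$. Let $I$ be a nonempty proper subset of $\{1,\dots,d\}$, let $\pi_W=\pi_I+O(\ep)$, and put $\varrho_i=|\pi_{W^\perp}VF_i|^2$. For $0<\kappa<\frac14$ and $1\le r\le\delta^{-2/3}$,
\[
\fint_{B(x,r)}\prod_j\rho_j^p\lesssim\prod_j(\rho_j*k_r(x))^p+r^{3\kappa p}\sum_{i\in I}(\varrho_i*k_r(x))^p\prod_{j\ne i}(\rho_j*k_r(x))^p.
\]
\end{proposition}

\pf{ of Theorem \ref{convex}} We may assume that the $F_j$ are saturated and that $\|F_j\|_2=1$. We must show that $\int\prod_j\rho_j^p\lesssim\delta^{dp}$. Let $s_0$ be a large dyadic constant, fixed in Step 2, and let $s_*$ be the least dyadic number with $s_*^{9/10}\ge\delta^{-1/2}$. If $\delta\gtrsim1$, the result follows from the inequalities of Bernstein and H\"older. So we assume that $s_0<s_*$ and $32s_*\le\delta^{-2/3}$. Below, $s$ and $s'$ are dyadic and at least $s_0$.

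\emph{Step 1: the stopping scale.} Put $m_j(x,s)=\rho_j*k_s(x)>0$. Call $(y,s)$ \emph{unbalanced} if $s\le\delta^{-2/3}$, $y\in s\Z^d$, and
\[
\max_jm_j(y,s)\ge s^{1/20}\min_jm_j(y,s).
\]
Define the $1$-Lipschitz function
\[
\ell(x)=\max\Big\{s_0,\ \max_{(y,s)\text{ unbalanced}}(s-|x-y|_\infty)\Big\}.
\]
Suppose that $s<s_*$ and $\ell(x)\le6s$. If $y$ is a point of $16s\Z^d$ nearest to $x$, then $(y,16s)$ is not unbalanced, since otherwise $\ell(x)\ge8s$. Thus $\max_jm_j(x,s)\lesssim s^{1/20}\min_jm_j(x,s)$, and Lemma \ref{alg} a) gives
\begin{equation}\label{bal}
(\rho*k_s)\,\Delta\phi\lesssim s^{1/20}\,(G*k_s):D^2\phi\qquad\text{on }\{\ell\le6s\}
\end{equation}
for every potential $\phi$.

\emph{Step 2: refining the tensor.} For $s<s_*$ choose smooth $\chi_s$ with $1_{\{\ell\le s\}}\le\chi_s\le1_{\{\ell<2s\}}$ and $|\nabla^m\chi_s|\lesssim_m s^{-m}$. For $s\ge s_*$ put $\chi_s=1$. Let $\Gamma_s=G*k_{s^{9/10}}$ and
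\[
T_s=\chi_s\Gamma_s+\sum_{s'>s}(\chi_{s'}-\chi_{s'/2})\Gamma_{s'}.
\]
All the terms are nonnegative, $T_s-T_{2s}=\chi_s(\Gamma_s-\Gamma_{2s})$, and $T_s=\Gamma_s$ for $s\ge s_*$. If $s'\sim s^{10/9}$ and $s'\ge6s$, then
\begin{equation}\label{back}
1_{\{\ell\le6s\}}\,G*k_s\lesssim\chi_{s'}\Gamma_{s'}\le T_{s'}.
\end{equation}

Fix a potential $\phi$ and let $J=\sup_s\int T_s:D^2\phi$, which is finite. For $s\ge s_*$, an integration by parts and the first part of Proposition \ref{cons} give $\int T_s:D^2\phi\lesssim\delta$. For $s<s_*$, split $\chi_s$ by a partition of unity subordinate to balls of radius $s$. The doubles of the relevant balls lie in $\{\ell\le6s\}$. Using Proposition \ref{refine}, then \eqref{bal}, then \eqref{back}, we find
\[
\int(T_s-T_{2s}):D^2\phi\lesssim s^{-1/10}\int_{\{\ell\le6s\}}(\rho*k_s)\,\Delta\phi\lesssim s^{-1/20}J.
\]
Summing, $J\le C\delta+Cs_0^{-1/20}J$, with $C$ independent of $s_0$. We fix $s_0$ so large that $J\lesssim\delta$. By Lemma \ref{serre}, $\int(\det T_s)^p\lesssim\delta^{dp}$ for every $s$.

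Let $r(x)=\min(\ell(x),s_*)^{9/10}$. The matrix $T_{s_0}(x)$ is a convex combination of matrices $\Gamma_s(x)$ with $s^{9/10}\sim r(x)$, so $T_{s_0}(x)\gtrsim G*k_{r(x)}(x)$. By Lemma \ref{alg} a) and \eqref{back} we conclude that
\begin{equation}\label{two}
\int\prod_j(\rho_j*k_{r(x)}(x))^p\,dx\lesssim\delta^{dp},\qquad\int_{\{\ell\le2s\}}\det(G*k_s)^p\lesssim\delta^{dp}.
\end{equation}

\emph{Step 3: below the stopping scale.} Since $r$ is $1$-Lipschitz, Fubini's theorem gives
\[
\int\prod_j\rho_j^p\lesssim\int\Phi,\qquad\Phi(x)=\fint_{B(x,r(x))}\prod_j\rho_j^p.
\]
Where $\ell=s_0$ we have $r(x)\sim1$, so $\Phi(x)\lesssim\prod_j(\rho_j*k_{r(x)}(x))^p$ by Lemma \ref{orth} a). This part is controlled by \eqref{two}.

If $\ell(x)>s_0$, take an unbalanced pair $(y,s)$ attaining the maximum in the definition of $\ell(x)$, and let $E_{y,s}$ be the set of points assigned to $(y,s)$. If this set is nonempty, then $\ell(y)=s$, because a pair giving a larger value at $y$ would give a larger value at $x$. Hence
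\[
E_{y,s}\subset Q_{y,s}:=\{|\cdot-y|_\infty<s\}\subset\{\ell\le2s\},\qquad r(x)\le s\ \text{ on }E_{y,s}.
\]
Apply Lemma \ref{alg} b) to the matrices $G_j*k_s(y)$, with $K=s^{1/(20d)}$. It gives $I$ and $W$ such that, with $\varrho_i$ as in Proposition \ref{flag},
\begin{equation}\label{gain}
\varrho_i*k_s(y)\prod_{j\ne i}m_j(y,s)\lesssim s^{-\frac1{20d}}\det(G*k_s(y))\qquad(i\in I).
\end{equation}
On $E_{y,s}$ we bound $\Phi$ by Proposition \ref{flag}, with $\kappa=1/(100d)$. The first terms add up to the first integral in \eqref{two}. In the remaining terms we replace $r(x)$ by a sum over dyadic $r\le s$ and apply Proposition \ref{log}. This is legitimate because $\varrho_i$ is the density of a saturated family of type $(i,\delta)$. By \eqref{gain}, their integral over $E_{y,s}$ is
\[
\lesssim s^{3\kappa p}(\log s)^{C+1}s^{-\frac p{20d}}\,s^d\det(G*k_s(y))^p\lesssim s^{-\frac p{100d}}\int_{Q_{y,s}}\det(G*k_s)^p.
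\]
For fixed $s$ the cubes $Q_{y,s}$ overlap boundedly, so by \eqref{two} the sum over $y$ is $\lesssim s^{-p/(100d)}\delta^{dp}$. Summing over $s$ finishes the proof. \qed

\pf{ of Proposition \ref{flag}} Write $Z=W^\perp$, $m=|I|$ and $t=r^\kappa$. We may take $r$ dyadic, changing it by a factor of at most $2$.

\emph{Exact splitting.} Let $H_j$ be of type $(j,1/t)$, with a larger value of $L$ allowed. Suppose that $|\pi_Z\nabla q|\lesssim1/t$ on the Fourier supports of the components of $H_j$ when $j\in I$. We claim that
\begin{equation}\label{split}
\int\prod_j|H_j|^{2p}\lesssim t^{-dp}\prod_j\|H_j\|_2^{2p}.
\end{equation}
The vectors $\pi_We_j$, $j\in I$, are within $O(\ep)$ of an orthonormal basis of $W$. The same is true of $\pi_Ze_j$, $j\notin I$, in $Z$. We use these bases to speak of types in $W$ and $Z$.

Consider a component of $H_j$ with $j\in I$. Let $B\subset Z$ be a closed ball of radius $O(1)$ containing the projection of its Fourier support, and put
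\[
\tilde q(\omega)=\min_{\xi\in B}q(\omega+\xi),\qquad\omega\in W.
\]
This function is convex. As a minimum of functions with the same properties, $\tilde q(\omega)-\frac L2|\omega|^2$ is concave and $\tilde q(\omega)-e_j\cdot\omega$ is $\ep$-Lipschitz. For $\zeta$ in the Fourier support, convexity gives
\[
q(\zeta)\ge\tilde q(\pi_W\zeta)\ge q(\zeta)-|\pi_Z\nabla q(\zeta)|\operatorname{diam}B,
\]
so $|\tilde q(\pi_W\zeta)|\lesssim1/t$. Therefore each slice $H_j(\cdot+z)$, $z\in Z$, is of type $(j,1/t)$ on $W$. Put $h_j(z)=\|H_j(\cdot+z)\|_{L^2(W)}$. By H\"older's inequality, with $(m-1)p+(d-m)p=1$, and Theorem \ref{convex} in dimension $m$,
\[
\int_{W+z}\prod_j|H_j|^{2p}\lesssim t^{-mp}\prod_jh_j(z)^{2p}.
\]

For $j\notin I$, take the Fourier transform of $H_j$ in $W$ and cut $W$ into cubes of side $1/t$. On the cube with centre $\omega_0$, use the symbol $q(\omega_0+\cdot)$ on $Z$. This exhibits $h_j$ as a constant multiple of the modulus of a family of type $(j,1/t)$ on $Z$. By H\"older's inequality, with $(d-m-1)p+mp=1$, and Theorem \ref{convex} in dimension $d-m$,
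\[
\int_Z\prod_jh_j^{2p}\lesssim t^{-(d-m)p}\prod_j\|H_j\|_2^{2p}.
\]
This proves \eqref{split}.

\emph{Near and far parts.} Let $\beta\in C_c^\infty(B(0,2))$ equal $1$ on $B(0,1)$, and put $g=t\pi_Z\nabla q_r$. For $i\in I$ write $F_i=F_i'+F_i''$, where $F_i'=\beta(g(D))F_i$. For $j\notin I$ put $F_j'=F_j$. All these families are saturated; call their densities $\rho_j'$ and $\rho_i''$. By \eqref{moll}, $|\partial^\alpha g|\lesssim r^{|\alpha|}$ for $|\alpha|\ge1$. So Lemma \ref{orth} b) applies to the symbols $\beta(g)$ and $(1-\beta(g))g/|g|^2$. Together with \eqref{sat}, it gives
\begin{equation}\label{far}
(\rho_i'+\rho_i'')*k_r\lesssim\rho_i*k_r,\qquad\rho_i''*k_r\lesssim|g(D)F_i|^2*k_r\lesssim t^2(\varrho_i+r^{-7/4}\rho_i)*k_r.
\end{equation}

Let $\Psi$ be as in the proof of Theorem \ref{MT}. Since $\delta\le1/r\le1/t$, for every $y$ the families $H_j=\Psi((\cdot-y)/t)F_j'$ satisfy the hypotheses of \eqref{split}. Hence
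\[
\fint_{B(y,t)}\prod_j(\rho_j')^p\lesssim\prod_j(\rho_j'*k_t(y))^p.
\]
We average over $y\in B(x,r)$ and apply Proposition \ref{log} between the scales $t$ and $r$. As $\log2r/\log2t\le1/\kappa$, the loss is only a constant. By \eqref{far}, the term containing only the $F_j'$ is bounded by $\prod_j(\rho_j*k_r(x))^p$.

Every other term contains some $F_i''$. For these we use Lemma \ref{orth} a) and Proposition \ref{log} between the scales $1$ and $r$. The loss is $(\log2r)^C\lesssim t^p$, so by \eqref{far} such a term is at most a constant times
\[
\big(t^3(\varrho_i+r^{-7/4}\rho_i)*k_r(x)\big)^p\prod_{j\ne i}(\rho_j*k_r(x))^p.
\]
Since $t^3r^{-7/4}\le1$, the proposition follows. \qed

\section{Determinants of constant sign}

Theorem \ref{OS} follows from Theorem \ref{MT} and the next decomposition.

\begin{lemma}\label{dec}
Let $U_1,\dots,U_d\subset B(0,1/c)$. Suppose that for all $v_j\in U_j$ we have $\det(v_1,\dots,v_d)\ge\theta$, and that any $d-1$ of the $v_j$ have a wedge product of norm at least $c$. Then $\prod_jU_j$ can be partitioned into product sets, $O(1)$ of them for each $m\ge0$, such that on each set of index $m$ the determinant is comparable to a constant $\gtrsim2^m\theta$.
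\end{lemma}

\pf{} After an initial splitting we may assume that the $U_j$ have diameter at most $s$, with $s=s(c,d)$ small. Let $v^0$ minimise the determinant on the product of their closures, with value $\theta_0\ge\theta$. If $\theta_0\ge s$, the determinant is comparable to $\theta_0$ and we are done.

Otherwise let $\nu$ be a unit vector orthogonal to $v_1^0,\dots,v_{d-1}^0$, so that $|\nu\cdot v_d^0|\lesssim\theta_0$. Expanding along the direction $\nu$,
\[
\det(v_1,\dots,v_d)=\sum_j(\nu\cdot v_j)\,D_j(v),
\]
where $D_j$ is, up to sign, the determinant of the projections onto $\nu^\perp$ of the $v_i$, $i\ne j$. For small $s$, each $D_j$ has constant sign and $|D_j|\sim1$. Put $h_j(v_j)=\operatorname{sgn}(D_j)\,\nu\cdot v_j$. Replacing only $v_j^0$ by $v_j$ gives a positive determinant, so $h_j\ge-C\theta_0$ on $U_j$. Since also $\det\ge\theta_0$, we obtain
\[
\det(v_1,\dots,v_d)\sim\max\{\theta_0,h_1(v_1),\dots,h_d(v_d)\}.
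\]
The set where this maximum equals $\theta_0$ is a product. The set where it lies in $(2^{m-1}\theta_0,2^m\theta_0]$, $m\ge1$, is a disjoint union of $d$ products, according to the first $j$ with $h_j>2^{m-1}\theta_0$. \qed

\pf{ of Theorem \ref{OS}} For i), apply Lemma \ref{dec} to the sets of normals, and Theorem \ref{MT} to each product. The bounds $(2^m\theta)^{-1/2}$ can be summed, because $\|\cdot\|_{2/(d-1)}^{\min(1,2p)}$ is subadditive. The same argument applies whenever the hypotheses of the lemma hold after a linear map and a rescaling of each vector by a factor that is essentially constant on each $S_j$, since these operations multiply the determinant by an essentially constant factor.

For ii) we use a Whitney decomposition, as in \cite[Lemma 1]{R}. After splitting the $S_j$ into $O(1)$ pieces and rotating, the normals have the form $\lambda(1,\xi)$ with $|\xi|\lesssim1$, where $|\lambda|\sim1$ and $\lambda$ has constant sign on each $S_j$. The three points $\xi_j$ are at mutual distance $\gtrsim\theta$.

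Given a triple, let $2^{-i}$ be the largest side length for which the dyadic squares containing the three points have pairwise disjoint closures. Then $\theta\lesssim2^{-i}\lesssim1$, and two of these squares are at distance $\sim2^{-i}$. Assign the triple to the first such pair, say the squares $\tau\ni\xi_1$ and $\tau'\ni\xi_2$. For fixed $\tau,\tau'$, the admissible $\xi_3$ form a set at distance at least $2^{-i}$ from $\tau\cup\tau'$. Cut it into $O(\log\frac2\theta)$ disjoint parts, on each of which the distance to $\tau$ is $\sim2^{-l}$ for some $l\le i$.

Let $\xi_\tau$ be the centre of $\tau$. Apply the linear map $(1,\xi)\mapsto(1,2^i(\xi-\xi_\tau))$ and multiply the third vector by $2^{l-i}$. The three vectors become bounded, with pairwise wedge products of norm $\gtrsim1$. So \eqref{main} holds on each of these products, with a uniform constant. By Cauchy--Schwarz, the sum over $l$ costs a factor $(\log\frac2\theta)^{1/2}$, and the sum over the pairs $\tau,\tau'$ with fixed $i$ costs a constant. There are $O(\log\frac2\theta)$ values of $i$, and the result follows. \qed

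\end{document}
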